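\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\T{{\mathcal T}}
\def\calo{{\mathcal O}}
\def\calg{{\mathcal G}}
\def\grS{{\rm gr}S}
\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Faithfulness of monodromy actions]
{On the faithfulness of monodromy actions on Calabi--Yau categories}
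\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 14F08; Secondary 14J32, 13D07}

\begin{abstract}
We determine all relations between the spherical twist by the structure sheaf of a
Calabi--Yau manifold and the twist by an ample, base point free line bundle. There is a
single relation for weighted hypersurfaces, and none otherwise. We also prove that
Kontsevich's monodromy representation is faithful for smooth Calabi--Yau complete
intersections of dimension at least two in weighted projective spaces, apart from double
covers, where we compute the kernel, and the family $X(6,6)$, which we leave open.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a Calabi--Yau manifold, by which we mean a smooth complex projective variety of
dimension $d\ge 2$ with trivial canonical bundle and $H^i(X,\calo)=0$ for $0<i<d$. Let
$\calo(1)$ be an ample line bundle. The derived category $D^b(X)$ then carries two basic
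autoequivalences, the line bundle twist and the Seidel--Thomas twist \cite{ST},
$$
\M(A)=A\otimes\calo(1),\qquad
\T(A)=\cone\bigl({\rm R}\Gamma(X,A)\otimes\calo\to A\bigr).
$$
We write $G\subset\aut(D^b(X))$ for the group they generate, and put $\L=\T\M$. If the
section ring $S=\bigoplus_j H^0(X,\calo(j))$ is a hypersurface, with equation of degree
$e$, then
\begin{equation}
\label{kontsevich}
\L^e\cong[2].
\end{equation}
This is due to Kontsevich and Aspinwall for the quintic \cite[\S7.1.4]{Asp}, and to
Canonaco and Karp in general \cite[Theorem 1.1]{CK}. For a complete intersection of degrees
$d_1,\ldots,d_\ell$, Herbst and Walcher \cite{HW} view $\L$ as the grading shift in a second
phase. They replace (\ref{kontsevich}) by the vanishing of a Koszul complex of functors,
which in K-theory reads $\prod_a(L^{d_a}-\id)=0$. For $\ell\ge2$ this is no longer a relation
in the group $G$.

In this paper we find all relations in $G$. The method is as follows.

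To an object $A$ we attach two integers. The first, $\mu(A)$, counts the morphisms
$\calo(-1)\to\calo$ that factor through $A$. The second, $\nu(A)$, counts the Serre dual
morphisms $\calo\to\calo(-1)[d]$ that do so. In section \ref{ranks} we show that nonzero
powers of $\M$ take objects with $\mu>0$ to objects with $\nu>0$, and that powers of $\L$ do
the opposite. The first fact holds because $S$ is a domain. The second needs the
nonvanishing of certain products in $\Ext_S(\bbC,\bbC)$, which we obtain in section
\ref{orbit} from the Poincar\'e--Birkhoff--Witt theorem. By the numerical results of
section \ref{prelim}, such products exist in every degree unless $S$ is a hypersurface. The
structure of $G$ then follows by ping-pong, in section \ref{main}.

If $S$ is a hypersurface of degree $e$ and one of its minimal generators has degree $e/2$,
we call $X$ a \emph{double cover}. We set
$$
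m=\begin{cases}
\infty & \text{if $S$ is not a hypersurface,}\\
e/2 & \text{if $X$ is a double cover,}\\
e & \text{for all other hypersurfaces.}
\end{cases}
$$

\begin{theorem}
\label{presentation}
Suppose that $\calo(1)$ is base point free, or that $X$ is a weighted complete intersection
other than $X(6,6)\subset\bbP^5(112233)$.
\begin{enumerate}
\item If $S$ is not a hypersurface, then $G$ is the free group on $\M$ and $\T$, and it
contains no shift $[k]$ with $k\ne0$.
\item If $S$ is a hypersurface, then
$G=\langle\,\M,\L\mid \M\L^m=\L^m\M\,\rangle$.
\end{enumerate}
\end{theorem}

In the base point free case nothing is assumed about the Picard rank, and $X$ need not lie
in a toric variety as a complete intersection. In that case we can also say which elements
of $G$ are as tame as the unipotent autoequivalences of \cite{HW}. Let $h$ denote the
categorical entropy of \cite{DHKK}.

\begin{theorem}
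\label{entropy}
Suppose that $\calo(1)$ is base point free, and let $g\in G$. Then either $h(g)\ge\log2$, or
$g$ is conjugate to a power of $\M$, $\T$ or $\L$ (up to a power of $\L^m$, if $m<\infty$).
Moreover $h(\M)=h(\T)=0$, and $h(\L)=0$ if and only if $S$ is a complete intersection ring.
\end{theorem}

Our motivation is the monodromy representation predicted by homological mirror symmetry, see
\cite{Horja,CK,HW}. For a weighted complete intersection of codimension $\ell\ge2$, the base
of the mirror family is $B=\bbP^1\setminus\{0,1,\infty\}$. For $\ell=1$ the point $\infty$ is
kept, as an orbifold point of order $e$. Kontsevich's representation is
$$
\rho:\pi_1(B)\to\aut(D^b(X))/\langle[2]\rangle,\qquad
\rho(\gamma_0)=\M,\quad\rho(\gamma_1)=\T,
$$
where $\gamma_0$ and $\gamma_1$ are the loops around the large volume point and the conifold
point. Relation (\ref{kontsevich}) says that $\rho$ is well defined. Theorem
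\ref{presentation} gives its kernel.

\begin{corollary}
\label{faithful}
Let $X$ be a weighted complete intersection other than $X(6,6)$. If $X$ is not a double
cover, then $\rho$ is injective. If it is, then $\ker\rho$ is the normal closure of the
commutator of $\gamma_0$ and $(\gamma_1\gamma_0)^{e/2}$.
\end{corollary}

In particular, $\rho$ is faithful for all smooth Calabi--Yau complete intersections of
dimension at least two in ordinary projective space. We do not know whether it is faithful
for $X(6,6)$.

As far as we know, $G$ had been determined in two situations. For K3 surfaces of Picard rank
one, Bayer and Bridgeland \cite{BB} computed the whole autoequivalence group by means of
stability conditions, see also \cite{NVdB}. In higher dimension one can read off $G$ from
its action on cohomology whenever that action has no further relations. Brav and Thomas
\cite{BT} proved this for seven of the fourteen hypergeometric families of threefolds, and
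there are further cases in \cite{BDN}. For the other seven families the image in
${\rm Sp}_4$ is arithmetic \cite{SV,Singh}, so that cohomology cannot detect faithfulness. We
return to these examples in section \ref{applications}.

\section{Preliminaries}
\label{prelim}

We write $\Hom^*(A,A')=\bigoplus_p\Hom(A,A'[p])$. For $i<j$, Kodaira vanishing and Serre
duality give
$$
\Hom^*(\calo(i),\calo(j))=S_{j-i},\qquad \Hom^*(\calo(j),\calo(i))=S_{j-i}^*[-d].
$$
It follows that the graded domain $S$ is Gorenstein of dimension $d+1$, with canonical module
$S$. Choose a minimal presentation $S=R/I$, where $R=\bbC[x_1,\ldots,x_n]$ has weights
$w_1\le\cdots\le w_n$. We put
$$
w=w_1+\cdots+w_n,\qquad r=\dim S_1,\qquad e=\min\{j: I_j\ne0\}\ge2 .
$$
The minimal $R$-free resolution of $S$ has length $n-d-1$, ends with $R(-w)$, and is
self-dual. So $e=w$ for a hypersurface. If $S$ is not a hypersurface, the second to last
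module of the resolution has a generator of degree $w-e$. Since the least degree of a
generator increases along a minimal resolution, we have $w-e\ge e$ in that case, and hence
\begin{equation}
\label{lowrelation}
e\le w-2 .
\end{equation}

We call $X$ a \emph{weighted complete intersection} if $I$ is generated by a regular sequence
whose degrees $d_1,\ldots,d_\ell$ are all different from the weights. Then $\sum_a d_a=w$.
These are the smooth Calabi--Yau complete intersections
$X(d_1,\ldots,d_\ell)\subset\bbP(w_1,\ldots,w_n)$ that avoid the orbifold points, with the
usual exclusion of linear cones.

\begin{definition}
Assume $r\ge2$, so that $w_1=w_2=1$. Define integers $\beta_j\ge0$ by
$$
\sum_{j\ge0}\beta_jt^j=\frac{1}{1-t^e}\prod_{i=3}^n(1+t^{w_i}).
$$
We say that $\calo(1)$ is \emph{gapless} if $r\ge2$ and $\beta_j>0$ for $0\le j\le m-2$.
\end{definition}

This is the only hypothesis used in the proof of Theorem \ref{presentation}. We verify it in
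the two cases listed there.

\begin{lemma}
\label{bpf}
If $\calo(1)$ is base point free, then it is gapless. Moreover $r\ge3$, and $\beta_j\ge2$ for
$1\le j\le m-3$.
\end{lemma}

\begin{proof}
Choose $d+1$ sections of $\calo(1)$ without common zero. They form a regular sequence, and
the quotient $\bar S$ is an Artinian Gorenstein ring with socle in degree $d+1$. The chosen
sections and lifts of minimal generators of $\bar S$ together generate $S$ minimally. In
particular $r=d+1+\dim\bar S_1\ge3$.

If $\bar S=\bbC\oplus\bar S_{d+1}$, the weights are $1,\ldots,1,d+1$, and $X$ is a double
cover with $m=d+1$. Then $\beta_j=\binom{d-1}{j}$ for $j\le m-2$, which proves the claim.

Otherwise the perfect pairing $\bar S_j\times\bar S_{d+1-j}\to\bar S_{d+1}$ shows that the
socle is decomposable, so that $w_i\le d$ for all $i$. If $\bar S_1\neq0$, then $r\ge d+2$.
If $\bar S_1=0$, then also $\bar S_d=0$, so the generators of $\bar S$ have degrees between
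$2$ and $d-1=r-2$. In both cases $r\ge4$ and $w_i\le r-2$ for all $i$.

Call a polynomial of degree $N$ \emph{full} if its coefficients in degrees $0$ and $N$ are
$1$, and those in between are at least $2$. Its product with $1+t^u$ is then full for every
$1\le u\le N$. Starting from $(1+t)^{r-2}$, we find that $\prod_{i\ge3}(1+t^{w_i})$ is full
of degree $w-2$. This proves the lemma for hypersurfaces, where $m\le w$. In the remaining
case, (\ref{lowrelation}) shows that division by $1-t^e$ makes all coefficients in positive
degree at least $2$.
\end{proof}

\begin{lemma}
\label{wci}
If $X$ is a weighted complete intersection other than $X(6,6)$, then $\calo(1)$ is gapless.
\end{lemma}

\begin{proof}
For $k\ge2$ the cyclotomic polynomial $\Phi_k=1-c_kt+\cdots$ has degree $\varphi(k)$, where
$c_k\in\{0,\pm1\}$ is the M\"obius function. The Hilbert series
$$
H_S(t)=\frac{\prod_a(1-t^{d_a})}{\prod_i(1-t^{w_i})}=1+\sum_{j\ge1}\chi(\calo(j))\,t^j
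$$
has its only pole at $t=1$, of order $d+1$. Hence $(1-t)^{d+1}H_S$ has degree $d+1$ and is a
product of polynomials $\Phi_k$ with $k\ge2$. Comparing linear terms gives
$r=\sum(\varphi(k)-c_k)$, the sum being over the factors. A summand equals $1$ for $k=6$,
equals $2$ for $k=2,4$, and is larger otherwise. As $d+1\ge3$, we can have $r\le2$ only if
the product is $\Phi_6^2$. Since the polynomials $1-t^k$ are multiplicatively independent,
$X$ is then $X(6,6)$. So $r\ge3$.

Let $q\ge3$ be maximal such that $w_j<w_1+\cdots+w_{j-1}$ for all $3\le j\le q$, and put
$\tau=w_1+\cdots+w_q\ge3$. By induction, every integer from $0$ to $\tau-2$ is a sum of some
of $w_3,\ldots,w_q$. Thus
\begin{equation}
\label{initial}
\beta_j>0\qquad\text{for }0\le j\le\tau-2 .
\end{equation}
If $e<\tau$, it follows that all $\beta_j$ are positive. Assume therefore $e\ge\tau$. Since
also $w_i\ge\tau$ for $i>q$, the rational function
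$$
F(t)=H_S(t)\prod_{i\le q}(1-t^{w_i})=\frac{\prod_a(1-t^{d_a})}{\prod_{i>q}(1-t^{w_i})}
$$
is congruent to $1$ modulo $t^\tau$. Write $F=\Psi/(1-t)^p$ with $\Psi$ a polynomial and
$p\ge0$ minimal. Then $\Psi$ has degree $\tau+p$, and
$$
t^{\tau+p}\,\Psi(1/t)=\pm\Psi(t),\qquad \Psi\equiv(1-t)^p \pmod{t^\tau}.
$$

Suppose $p\ge\tau$. Then $\Psi$ is a product of polynomials $\Phi_k$ with $k\ge2$, and
$\sum\varphi(k)=\tau+p\le2p=\sum2c_k$. But $\varphi(k)\ge2c_k$, with equality only for $k=6$.
So $\Psi=\Phi_6^p$ and $F=(1+t^2+t^3+\cdots)^p$, which contradicts $\tau\ge3$.

Hence $p<\tau$. The congruence determines the coefficients of $\Psi$ in degrees below $\tau$,
and the symmetry determines all others. This gives $\Psi=(1-t)^p(1\pm t^\tau)$, that is,
$$
F=1-t^\tau\qquad\text{or}\qquad F=(1-t^{2\tau})/(1-t^\tau).
$$
So $X$ is a hypersurface of degree $\tau$, or a double cover of degree $2\tau$. In both cases
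$m\le\tau$, and (\ref{initial}) concludes the proof.
\end{proof}

\begin{remark}
\label{k3}
If $r\ge3$ and $e=2$, then all $\beta_j$ are positive. Consequently every ample line bundle
on a K3 surface is gapless. Indeed, by \cite{SD} it is either base point free, or its moving
part is at least twice an elliptic pencil, which produces a quadratic relation.
\end{remark}

\section{The residue field and the orbit of the structure sheaf}
\label{orbit}

The ring $S$ records the morphisms between the objects $\M^j(\calo)$. We now describe the
morphisms between the objects
$$
P_j=\L^j(\calo),\qquad j\in\bbZ .
$$
Since $\T(\calo)\cong\calo[1-d]$, the two sequences share two consecutive members up to shift:
\begin{equation}
\label{shared}
P_0=\calo,\qquad P_{-1}\cong\calo(-1)[d-1].
\end{equation}

Let $\grS$ be the category of finitely generated graded $S$-modules, and let $\bbC$ denote the
residue field. We grade the Yoneda algebra $E=\Ext^*_S(\bbC,\bbC)$ by internal degree,
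$$
E_j=\bigoplus_p\Ext^p_{\grS}(\bbC(j),\bbC).
$$
Each $E_j$ is finite dimensional. We have $E_j=0$ for $j<0$, $E_0=\bbC$ and $E_1=S_1^*$.

\begin{proposition}
\label{koszul}
Let $J\subset\bbZ$ be a finite interval. There are isomorphisms
$$
\Hom^*(P_i,P_j)\cong E_{i-j}\qquad(i,j\in J,\ i>j)
$$
that take composition to the Yoneda product.
\end{proposition}

\begin{proof}
After applying a power of $\L$ we may assume $J\subset\bbZ_{\ge0}$. Let $F$ be the minimal
free resolution of $\bbC$ over $S$. For $j\ge0$, let $Q_j\subset F(j)$ be the subcomplex
formed by the summands $S(a)$ with $a\ge0$. It is a finite complex. The quotient
$Z_j=F(j)/Q_j$ consists of summands $S(a)$ with $a<0$. For degree reasons,
$$
\Hom^*(Q_i,Z_j)=0=\Hom^*(Z_i,\bbC(j))\qquad(i,j\ge0)
$$
in $D^b(\grS)$. So for all $i,j\ge0$ we obtain isomorphisms, compatible with composition,
\begin{equation}
\label{homQ}
\Hom^*(Q_i,Q_j)\cong\Hom^*(Q_i,\bbC(j))\cong\Hom^*(\bbC(i),\bbC(j))=E_{i-j}.
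\end{equation}

Let $N$ be a finite complex of free graded modules, $N_0$ its part of internal degree zero,
and $\widetilde N$ the associated complex of sheaves. Up to shift, the cone of
\begin{equation}
\label{sections}
N_0\to{\rm R}\Gamma(X,\widetilde N)
\end{equation}
is the degree zero part of the local cohomology of $N$. Since $S$ is its own canonical module,
local duality identifies it with a shift of the dual of $(N^\vee)_0$. So (\ref{sections}) is a
quasi-isomorphism whenever $(N^\vee)_0$ is acyclic. By (\ref{homQ}) this holds for
$N=Q_i^\vee\otimes Q_j$ with $i>j$, because $E_{j-i}=0$. Therefore
$\Hom^*(\widetilde Q_i,\widetilde Q_j)\cong E_{i-j}$ for $i>j$.

It remains to show that $\widetilde Q_j\cong P_j$. This is clear for $Q_0=S$. The quotient of
$Q_{j+1}$ by its subcomplex $Q_j(1)$ is $U\otimes S$ for a graded vector space $U$, so there
is a triangle
$$
U[-1]\otimes S\to Q_j(1)\to Q_{j+1}.
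$$
The complex $(Q_{j+1})_0=F(j+1)_0$ is acyclic, so $U[-1]\to Q_j(1)_0$ is a quasi-isomorphism.
The same is true of (\ref{sections}) for $N=Q_j(1)$, since $(N^\vee)_0=0$. Hence the first
arrow of the triangle sheafifies to the evaluation map of $\widetilde Q_j(1)$, and
$\widetilde Q_{j+1}\cong\T\M(\widetilde Q_j)$.
\end{proof}

Proposition \ref{koszul} is essentially known. It reflects Orlov's equivalence between
$D^b(X)$ and the graded singularity category of $S$ \cite{Orlov1}, under which $\L$
corresponds to the grading shift \cite[\S5]{KMV}. The next lemma is the part of
(\ref{kontsevich}) that we need, together with its analogue for double covers.

\begin{lemma}
\label{central}
Let $S$ be a hypersurface. Then $P_m\cong\calo[1]$ if $X$ is a double cover, and
$P_m\cong\calo[2]$ otherwise. In both cases $\L^m$ is central in $G$.
\end{lemma}

\begin{proof}
By \cite{Tate}, the resolution $F$ is obtained from the Koszul complex on $x_1,\ldots,x_n$ by
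adjoining a divided power variable of homological degree $2$ and internal degree $e=w$. If
$m=e$, then $Q_m$ contains the whole (twisted) Koszul complex, with quotient $S[2]$. The
Koszul complex is exact on $X$, so $P_m\cong\calo[2]$.

For a double cover we have $w_n=m=w_1+\cdots+w_{n-1}$. Then $Q_m$ contains the Koszul complex
on $x_1,\ldots,x_{n-1}$, with quotient $S[1]$. This Koszul complex is again exact on $X$. For
a common zero of $x_1,\ldots,x_{n-1}$ would be a base point of $\calo(j)$ for all $j$ not
divisible by $m$, contrary to ampleness.

Conjugating $\T$ by an autoequivalence $g$ gives the twist by $g(\calo)$
\cite[Lemma 8.21]{Huy}, and twists are insensitive to shifts. So $\L^m$ commutes with $\T$,
and $\L$ and $\T$ generate $G$.
\end{proof}

Unlike $S$, the algebra $E$ has zero divisors. As a substitute we use the following structure
theorem, see \cite[\S7.1 and Theorem 10.2.1]{Avr}. The algebra $E$ is the universal enveloping
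algebra of the homotopy Lie superalgebra $\pi=\bigoplus_{p\ge1}\pi^p$ of $S$, compatibly with
the internal grading. The odd space $\pi^1=\Ext^1_S(\bbC,\bbC)$ is dual to the space of
minimal generators of $S$, and the even space $\pi^2$ is dual to the space of minimal
generators of $I$. By the Poincar\'e--Birkhoff--Witt theorem, the associated graded algebra
${\rm gr}\,E$ for the filtration by word length is the free supercommutative algebra on $\pi$.

\begin{lemma}
\label{pbw}
Let $r\ge2$ and $0\ne\xi\in E_1$.
\begin{enumerate}
\item Multiplication by $\xi$ from $E_1$ to $E_2$ has rank at least $r-1$.
\item Let $\lambda$ be a linear form on $E_1$ with $\lambda(\xi)=0$. Let $\Xi$ be a
$k\times k$ matrix over $E_1$ such that $\lambda(\Xi)$ is the identity matrix. Then for all
$j\ge0$ the two maps $E_j^k\to E_{j+2}^k$ given by $\eta\mapsto\xi\,\eta\,\Xi$ on rows and by
$\eta\mapsto\Xi\,\eta\,\xi$ on columns have rank at least $k\beta_j$.
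\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because ${\rm gr}\,E$ contains the exterior algebra of $E_1$.

For (2) we may assume $k>0$, so that $\lambda\neq0$. Choose a basis $\xi_1,\ldots,\xi_n$ of
$\pi^1$, with $\xi_i\in E_{w_i}$, such that $\xi_2=\xi$, $\lambda(\xi_1)=1$, and
$\lambda(\xi_i)=0$ for $2\le i\le r$. Then
$$
\Xi=\xi_1\cdot\id+\xi_2C_2+\cdots+\xi_rC_r
$$
with scalar matrices $C_i$. Choose also $0\ne\zeta\in\pi^2\cap E_e$. The monomials
$\xi_{i_1}\cdots\xi_{i_p}\zeta^q$ of internal degree $j$, with $3\le i_1<\cdots<i_p$, span a
subspace $V_j\subset E_j$ of dimension $\beta_j$.

Let $0\ne\eta\in V_j^k$, and let $\bar\eta\in({\rm gr}\,E)^k$ be its leading term. It involves
neither $\xi_1$ nor $\xi_2$. The terms of $\xi_2\,\bar\eta\,\Xi$ that involve $\xi_1$
therefore add up to $\xi_2\,\bar\eta\,\xi_1\ne0$. Hence $\xi\,\eta\,\Xi\ne0$. In the same way
$\Xi\,\eta\,\xi\ne0$. So both maps are injective on $V_j^k$.
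\end{proof}

\section{Ranks in the two phases}
\label{ranks}

Throughout this section we assume $r\ge2$. Serre duality provides traces
$\tr:\Ext^d(A,A)\to\bbC$, which we extend by zero to the other degrees. The pairing
$\tr(fg)$ between $\Hom^*(A,A')$ and $\Hom^*(A',A)$ is perfect and graded symmetric.

For a homogeneous element $\psi\in\Hom^*(U,V)$ and an object $A$, let $\rk_A\psi$ be the rank
of the induced map
$$
\Hom^*(A,U)\to\Hom^*(A,V).
$$
It equals the rank of the bilinear form $\tr(\psi fg)$ on $\Hom^*(A,U)\times\Hom^*(V,A)$, and
hence also the rank of the induced map $\Hom^*(V,A)\to\Hom^*(U,A)$.

\begin{lemma}
\label{factor}
Let $\psi\in\Hom^*(U,V)$ be homogeneous, and let $A\in D^b(X)$.
\begin{enumerate}
\item If $\rk_A\psi=k$, there is a morphism $\phi:V^k\to U^k$ that factors through $A$ and
whose entries satisfy $\tr(\psi\phi_{ij})=\delta_{ij}$. Here $U^k$ and $V^k$ stand for sums of
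$k$ suitably shifted copies of $U$ and $V$.
\item If a morphism $\phi:U'\to V'$ factors through $A$, then $\rk_A\psi$ is at least the rank
of each of the maps
\begin{align}
\Hom^*(V',U)&\to\Hom^*(U',V), & \eta&\mapsto\psi\,\eta\,\phi,\label{first}\\
\Hom^*(V,U')&\to\Hom^*(U,V'), & \eta&\mapsto\phi\,\eta\,\psi.\label{second}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose homogeneous $f_1,\ldots,f_k\in\Hom^*(A,U)$ and
$g_1,\ldots,g_k\in\Hom^*(V,A)$ with $\tr(\psi f_ig_j)=\delta_{ij}$, and put
$\phi_{ij}=f_ig_j$. For (2), note that (\ref{first}) factors through
$\Hom^*(A,U)\to\Hom^*(A,V)$, and (\ref{second}) factors through
$\Hom^*(V,A)\to\Hom^*(U,A)$.
\end{proof}

The shifts in (1) do not affect the total spaces $\Hom^*$, and we continue to suppress them.
We apply the lemma to the pair (\ref{shared}). Its morphisms in one direction are the sections
$s\in S_1$. In the other direction, evaluation at a point $x\in X$ defines, up to a scalar, a
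class
$$
\xi_x\in S_1^*=\Ext^d(\calo,\calo(-1)).
$$
These classes span $S_1^*$, and $\xi_x=0$ exactly when $x$ is a base point of $\calo(1)$.

\begin{definition}
For $A\in D^b(X)$ we put
$$
\mu(A)=\max_{x\in X}\,\rk_A\xi_x,\qquad \nu(A)=\max_{s\in S_1}\,\rk_A s .
$$
\end{definition}

\begin{remark}
\label{meaning}
The description by traces shows that $\mu(A)>0$ if and only if some nonzero morphism
$\calo(-1)\to\calo$ factors through a shift of $A$. Such an object is supported on all of $X$.
In particular $\mu(\calo)>0$ and $\mu(\calo_x)=0$. On the other hand, $\nu(\calo_x)=1$ if $x$
is not a base point.
\end{remark}

\begin{proposition}
\label{pingpong}
For all $A\in D^b(X)$ and all nonzero integers $a$ and $b$,
\begin{align}
\nu(\M^aA)&\ \ge\ \dim S_{|a|-1}\cdot\mu(A),\label{Mstep}\\
\mu(\L^bA)&\ \ge\ \beta_{|b|-1}\cdot\nu(A),\label{Lstep}\\
\mu(\L\M A)&\ \ge\ (r-1)\cdot\mu(A).\label{LMstep}
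\end{align}
\end{proposition}

\begin{proof}
We begin with (\ref{Mstep}). Let $k=\mu(A)$. By Lemma \ref{factor}(1) there is a morphism
$\phi:\calo(-1)^k\to\calo^k$ that factors through $A$ and is invertible at some point. So
$\phi$ is a matrix over $S_1$ with $\det\phi\ne0$. The same matrix, viewed as a morphism
$\calo(a-1)^k\to\calo(a)^k$, factors through $\M^aA$. Take for $\psi$ any nonzero section
$s:\calo(-1)\to\calo$. For $a<0$, the map (\ref{first}) restricts to
$$
\Hom(\calo(a),\calo(-1))^k\to\Hom(\calo(a-1),\calo)^k,\qquad\eta\mapsto s\,\eta\,\phi .
$$
For $a>0$, the map (\ref{second}) restricts to
$$
\Hom(\calo,\calo(a-1))^k\to\Hom(\calo(-1),\calo(a))^k,\qquad\eta\mapsto\phi\,\eta\,s .
$$
In both cases this is a map $S_{|a|-1}^k\to S_{|a|+1}^k$, and it is injective because $S$ is a
domain. This proves (\ref{Mstep}).

For (\ref{LMstep}), we keep the morphism $\phi:\calo^k\to\calo(1)^k$ through $\M A$. Choose
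$x$ outside the base locus, and let $\psi=\L^{-1}(\xi_x)\in\Hom^*(P_{-1},P_{-2})$. Then
$\mu(\L\M A)\ge\rk_{\M A}\psi$. The map (\ref{first}) is the composition
$$
\Hom^*(\calo(1),P_{-1})^k\xrightarrow{\ \phi\ }\Hom^*(P_0,P_{-1})^k
\xrightarrow{\ \psi\ }\Hom^*(P_0,P_{-2})^k .
$$
The first arrow is surjective, being Serre dual to the injection $\phi:S_1^k\to S_2^k$. The
second has rank at least $(r-1)k$ by Proposition \ref{koszul} and Lemma \ref{pbw}(1).

For (\ref{Lstep}), we apply Proposition \ref{koszul} to an interval containing $-1$, $0$,
$b-1$ and $b$. It provides two isomorphisms
\begin{align*}
\theta_0&:S_1^*=\Hom^*(P_0,P_{-1})\cong E_1,\\
\theta_b&:S_1^*=\Hom^*(P_0,P_{-1})\xrightarrow{\ \L^b\ }\Hom^*(P_b,P_{b-1})\cong E_1 .
\end{align*}
A section $s\in S_1$ determines the linear form $\lambda=s\circ\theta_b^{-1}$ on $E_1$, and
the section $s'=\lambda\circ\theta_0\in S_1$. The assignment $s\mapsto s'$ is a linear
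automorphism. Since $r\ge2$, the complement of the base locus has an image of positive
dimension in $\bbP(S_1^*)$, and this constructible set meets a general hyperplane. So for
general $s$ there is a point $x$ with $\xi_x\ne0$ and $s'(x)=0$. Also
$\rk_As=\nu(A)=:k$ for general $s$. Fix such $s$ and $x$, and put $\xi=\theta_0(\xi_x)$. Then
$\xi\ne0$ and $\lambda(\xi)=0$.

By Lemma \ref{factor}(1) there is a morphism $\phi:P_0^k\to P_{-1}^k$ through $A$ whose
entries pair with $s$ to $\delta_{ij}$. Then $\L^b\phi:P_b^k\to P_{b-1}^k$ factors through
$\L^bA$, and its matrix $\Xi=\theta_b(\phi)$ satisfies $\lambda(\Xi)=\id$. We apply Lemma
\ref{factor}(2) to this morphism and to $\psi=\xi_x$. For $b>0$, the map (\ref{first}) is
$$
\Hom^*(P_{b-1},P_0)^k\to\Hom^*(P_b,P_{-1})^k,\qquad\eta\mapsto\xi\,\eta\,\Xi .
$$
For $b<0$, the map (\ref{second}) is
$$
\Hom^*(P_{-1},P_b)^k\to\Hom^*(P_0,P_{b-1})^k,\qquad\eta\mapsto\Xi\,\eta\,\xi .
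$$
If $|b|=1$, we restrict to vectors $\eta$ whose entries are multiples of the identity. By
Proposition \ref{koszul}, we then have in all cases one of the maps
$E_{|b|-1}^k\to E_{|b|+1}^k$ of Lemma \ref{pbw}(2). Its rank is at least $k\beta_{|b|-1}$.
\end{proof}

Ping-pong was applied to a pair of twists by Keating \cite{Keating}, see also
\cite{Volkov,BK}. Those arguments compare dimensions of Hom spaces, whereas ours compares
ranks of morphisms. The function $\rk_A$ is an example of a rank function in the sense of
Chuang and Lazarev \cite{CL}.

\section{Autoequivalences: All relations}
\label{main}

By Lemmas \ref{bpf} and \ref{wci}, the following result contains Theorem \ref{presentation}.
By Remark \ref{k3}, it also covers all polarized K3 surfaces.

\begin{theorem}
\label{general}
Let $\calo(1)$ be a gapless ample line bundle on a Calabi--Yau manifold $X$, and let $x$ be a
point outside its base locus. Consider a word
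\begin{equation}
\label{word}
g=\L^{b_1}\M^{a_1}\L^{b_2}\cdots\M^{a_{k-1}}\L^{b_k},
\qquad k\ge1,\quad a_i\ne0,\quad 0<|b_i|<m .
\end{equation}
Then
\begin{equation}
\label{estimate}
\mu(g(\calo_x))\ \ge\ \prod_{i=1}^k\beta_{|b_i|-1}\ \prod_{i=1}^{k-1}\dim S_{|a_i|-1}\ >\ 0 ,
\end{equation}
so that $g(\calo_x)$ is supported on all of $X$. Moreover, statements (1) and (2) of Theorem
\ref{presentation} hold.
\end{theorem}

\begin{proof}
We start from $\nu(\calo_x)=1$ and apply (\ref{Lstep}) and (\ref{Mstep}) alternately. This
gives the first inequality in (\ref{estimate}). The product is positive because $\calo(1)$ is
gapless and $S_1\ne0$.

Let $\widehat G$ be the free group on $\M$ and $\L$ if $m=\infty$, and its quotient by the
relation $\M\L^m=\L^m\M$ if $m<\infty$. By Lemma \ref{central} it surjects onto $G$. Every
element of $\widehat G$ can be written as
$$
z\,\M^a\qquad\text{or}\qquad \M^a\,z\,g\,\M^{a'},
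$$
with $a,a'\in\bbZ$ and $g$ as in (\ref{word}). Here $z$ is a power of $\L^m$ if $m<\infty$,
and $z=1$ if $m=\infty$.

Suppose that an element of the second kind acts as a shift. Then $zg(\calo_x)$ is a shift of
$\calo_x$, so $\mu(zg(\calo_x))=0$. By Lemma \ref{central}, $z$ takes $\calo(-1)$ and $\calo$
to $\calo(-1)[c]$ and $\calo[c]$ for some $c$. By Remark \ref{meaning}, it therefore preserves
the condition $\mu>0$. This contradicts (\ref{estimate}).

An element $z\M^a$ of the first kind takes $\calo$ to $\calo(a)[c]$, where $c=0$ only if $z=1$
in $\widehat G$. So it acts as a shift only if $a=0$, and as the identity only if also $z=1$.
Thus $\widehat G\to G$ is an isomorphism, and for $m=\infty$ there is no nontrivial shift in
$G$. Finally, $\M$ and $\T=\L\M^{-1}$ are free generators whenever $\M$ and $\L$ are.
\end{proof}

\begin{remark}
For $X(6,6)$ we have $r=2$, and $\beta_j=0$ exactly for $j=1$. So the product in
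(\ref{estimate}) is still positive for every word in which no $b_i$ equals $\pm2$. This
restriction cannot be dropped: $\L^2(\calo_x)$ is supported on the member of the pencil
$|\calo(1)|$ through $x$. Our argument does not decide whether $G$ is free in this case.
\end{remark}

\section{Applications}
\label{applications}

\subsection{Monodromy representations}\

We prove Corollary \ref{faithful}. For $\ell\ge2$ the group $\pi_1(B)$ is free on $\gamma_0$
and $\gamma_1$, and the claim is Theorem \ref{presentation}(1). For $\ell=1$ we have
$\pi_1(B)=\langle\gamma_0,\gamma_1\mid(\gamma_1\gamma_0)^e\rangle$. By (\ref{kontsevich}) the
even shifts are the powers of $\L^e$, so the image of $\rho$ is
$$
\langle\,\M,\L\mid\L^e=1,\ \M\L^m=\L^m\M\,\rangle .
$$
If $m=e$, the second relation is redundant. If $m=e/2$, it is the commutator in the
statement. \qed

We can also describe the group generated by the conjugates of the conifold monodromy. Let
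$\T_i=\M^i\T\M^{-i}$ be the spherical twist by $\calo(i)$.

\begin{corollary}
Let $\calo(1)$ be gapless. The group generated by the twists $\T_i$, $i\in\bbZ$, is free. A
basis is given by all the $\T_i$ if $S$ is not a hypersurface, and by $\T_0,\ldots,\T_{m-1}$
if it is.
\end{corollary}

\begin{proof}
This group is the kernel of the homomorphism $G\to\bbZ$ with $\M\mapsto1$ and $\T\mapsto0$. If
$G$ is free, the kernel is free on the $\T_i$. Otherwise we use
$\L^m=\T_0\cdots\T_{m-1}\M^m$. By Reidemeister--Schreier, the kernel is presented by the
relations $\T_i\cdots\T_{i+m-1}=\T_{i+1}\cdots\T_{i+m}$ for $i\in\bbZ$. Those with $i\ge0$
eliminate $\T_m,\T_{m+1},\ldots$, and those with $i<0$ eliminate $\T_{-1},\T_{-2},\ldots$.
\end{proof}

\begin{remark}
We do not expect Corollary \ref{faithful} to extend to all families with several parameters.
The mirror of the bicubic in $\bbP^2\times\bbP^2$ is given by
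$$
x_1+x_2+u^3/(x_1x_2)+y_1+y_2+1/(y_1y_2)=v ,
$$
and it is singular over the nine lines $v=3(\omega u+\omega')$ with $\omega^3=\omega'^3=1$.
Three of these meet at $(u,v)=(-1,0)$, where the fibre has three distinct nodes. The three
Dehn twists commute, whereas the meridians of three concurrent lines do not.
\end{remark}

\subsection{Proof of the entropy theorem}\

For large $N$ the object $\calg=\calo\oplus\cdots\oplus\calo(N)$ is a split generator of
$D^b(X)$ \cite[Theorem 4]{Orlov2}. By \cite[\S2]{DHKK} and Serre duality,
$$
h(g)=\lim_{j\to\infty}\frac1j\log\dim\Hom^*(g^j\calg,\calg),
$$
and any other split generator gives the same limit. The entropy is invariant under conjugation
and inversion. By Lemma \ref{central}, it is also unchanged when $g\in G$ is multiplied by
$\L^m$.

Let $\calo(1)$ be base point free, and suppose that $g$ is not conjugate to a power of $\M$,
$\T$ or $\L$, up to powers of $\L^m$. We may then assume that
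$$
g=(\L^{b_1}\M^{a_1})\cdots(\L^{b_k}\M^{a_k}),\qquad k\ge1,\quad a_i\ne0,\quad0<|b_i|\le m/2 .
$$
By (\ref{Mstep}) and (\ref{Lstep}), none of the $k$ factors decreases $\mu$. We claim that,
possibly after replacing $g$ by a conjugate of its inverse, one of them at least doubles $\mu$.

If some $|a_i|\ge2$, this holds because $\dim S_{|a_i|-1}\ge r\ge3$. If some $|b_i|\ge2$, then
$m\ge4$ and $1\le|b_i|-1\le m-3$, so it holds by Lemma \ref{bpf}. Suppose that all exponents
are $\pm1$. The cyclic sequence $b_1,-a_1,\ldots,b_k,-a_k$ is not constant, because $g$ is not
conjugate to a power of $\T=\L\M^{-1}$. So it contains $+1$ followed by $-1$. This means that
$b_i=a_i=1$ or $a_i=b_{i+1}=-1$ for some $i$. In the first case $\L\M$ is a factor of $g$. In
the second case it is a factor of a cyclic permutation of $g^{-1}$. The claim now follows from
(\ref{LMstep}). We conclude that
$$
\dim\Hom^*(g^j\calo,\calo)\ \ge\ \mu(g^j\calo)\ \ge\ 2^j ,
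$$
and hence $h(g)\ge\log2$.

The dimensions of $\Hom^*(\M^j\calg,\calg)$ grow polynomially. Those of
$\Hom^*(\T^j\calg,\calg)$ grow at most linearly, since each application of $\T$ attaches the
same number of shifted copies of $\calo$. So $h(\M)=h(\T)=0$.

It remains to treat $\L$. The complex $Q_j$ consists of one copy of $S(j)$ and of summands
$S(a)$ with $0\le a<j$. Hence $P_0\oplus\cdots\oplus P_N$ is a split generator as well. By
Proposition \ref{koszul}, $h(\L)=0$ if and only if $\dim E_j$ grows subexponentially. If $S$
is a complete intersection, then
$\sum_j\dim E_j\,t^j=\prod_i(1+t^{w_i})/\prod_a(1-t^{d_a})$ by \cite{Tate}, and the growth is
polynomial. If it is not, then $\dim\Ext^p_S(\bbC,\bbC)$ grows exponentially in $p$
\cite[\S8.2]{Avr}. By the graded form of Serre's bound \cite[Proposition 3.3.2]{Avr}, this
space lies in internal degrees at most $wp$. So $\sum_{j\le wp}\dim E_j$ grows exponentially,
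and $h(\L)>0$. This proves Theorem \ref{entropy}. \qed

The entropy of the particular element $\T\M^{-1}$ was computed by Fan \cite{Fan}. For the
classification of autoequivalences by entropy on K3 surfaces of Picard rank one, see
\cite{Wang} and the work of Fan and Lai discussed there.

\subsection{Some examples}\

Thirteen of the fourteen families of threefolds listed in \cite[\S5.3]{HW} have smooth
members, the exception being $X(2,12)$. Leaving aside $X(6,6)$, we obtain:
$$
\begin{array}{|c|l|l|}
\hline
m & \text{thin in ${\rm Sp}_4$} & \text{arithmetic in ${\rm Sp}_4$}\\
\hline
4 & X(8) & \\
5 & X(5) & X(10)\\
6 & & X(6)\\
\infty & X(2,4),\ X(2,6), & X(3,3),\ X(3,4),\\
 & X(2,2,3),\ X(2,2,2,2) & X(4,4),\ X(4,6)\\
\hline
\end{array}
$$
In the middle column, Theorem \ref{presentation} agrees with the groups found on cohomology in
\cite{BT}. In the right column, the derived category sees much more than cohomology does.

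\begin{corollary}
For $X(3,3)$, $X(3,4)$, $X(4,4)$ and $X(4,6)$, the elements of $G$ that act trivially on
$H^*(X,\bbQ)$ form a free group of infinite rank. For $X(3,3)$ and $X(4,4)$, each of them
except the identity has entropy at least $\log2$.
\end{corollary}

\begin{proof}
Both $\M$ and $\T$ act trivially on the odd cohomology $H^3(X,\bbQ)$. Let $M$ and $L$ be the
actions of $\M$ and $\L$ on the four-dimensional even cohomology. Since
$L(v)=M(v)-\chi(M(v))\,[\calo]$, the difference $L-M$ has rank one, and
$$
\det(1-tM)=(1-t)^4,\qquad
\frac{\det(1-tL)}{\det(1-tM)}=1+\sum_{j\ge1}\chi(\calo(j))\,t^j=H_S(t).
$$
So $L$ has characteristic polynomial $\Phi_3^2$, $\Phi_3\Phi_4$, $\Phi_4^2$ or $\Phi_4\Phi_6$,
respectively. By Levelt's theorem \cite[Theorem 3.5]{BH}, $M$ and $L$ are simultaneously
conjugate to companion matrices. By \cite{SV,Singh}, these generate an arithmetic subgroup of
${\rm Sp}_4$, which contains $\bbZ^2$. The kernel is therefore a nontrivial normal subgroup of
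infinite index in the free group $G$. Such a subgroup is free of infinite rank.

For $X(3,3)$ and $X(4,4)$ the bundle $\calo(1)$ is base point free. The matrices $M$ and
$LM^{-1}$ are nontrivial and unipotent, and $L$ is a companion matrix with a repeated
eigenvalue. So all three have infinite order, and no nontrivial element of the kernel is
conjugate to a power of $\M$, $\T$ or $\L$. Now apply Theorem \ref{entropy}.
\end{proof}

For these autoequivalences the entropy exceeds the logarithm of the spectral radius on
cohomology. The first examples of this phenomenon in odd dimension are due to Barbacovi and
Kim \cite{BKim}.

\end{document}
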